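\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Park}{{\sf Park}}
\newcommand{\Shi}{{\sf Shi}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\symm}{{\mathfrak{S}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\AAA}{{\mathcal{A}}}
\newcommand{\BBB}{{\mathcal{B}}}
\newcommand{\UU}{{\mathbf{U}}}

\begin{document}

\title{Parking structures: Shi hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

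\begin{abstract}
The extended Shi arrangements are the geometric source of Fuss parking functions, but they are only defined for Weyl groups. For any irreducible real reflection group $W$ of rank $n$ and Coxeter number $h$, and any $k \geq 1$, we define a nonlinear substitute, the {\sf Shi hypersurface}. We prove the following.
\begin{itemize}
\item Its cone is a free divisor with exponents $(1,kh,\dots,kh)$.
\item Its complement deformation retracts onto a finite complex made of $(kh+1)^n$ blocks, indexed by the $k$-$W$-noncrossing parking functions.
\item Its complement is a $K(\pi,1)$.
\end{itemize}
Freeness and asphericity persist on every flat. The freeness and the retraction extend to well-generated complex reflection groups. Asphericity comes from a Helly theorem for parking functions: cosets of noncrossing parabolic subgroups which meet pairwise have a common element.
\end{abstract}
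\maketitle

\section{Introduction}

Armstrong, Reiner, and Rhoades \cite{ARR} attached noncrossing, algebraic, and nonnesting parking spaces to a reflection group $W$, and Rhoades \cite{Rhoades} extended all three to any Fuss parameter $k$. The first two exist for every real reflection group. The third is built from the extended Shi arrangement, and it is pointed out in \cite[Sections 9 and 10]{Rhoades} that this construction has no known counterpart for noncrystallographic or complex groups.

In this paper we give a counterpart of the Shi arrangement for these groups by allowing its hyperplanes to bend. We begin with the properties we want to keep.

\subsection{Extended Shi arrangements}
Let $\Phi$ be an irreducible crystallographic root system of rank $n$ and Coxeter number $h$. The arrangement $\Shi^k(\Phi)$ consists of the hyperplanes $\langle x,\alpha\rangle = m$ with $\alpha \in \Phi^+$ and $-k < m \leq k$. It has the following properties (see \cite{Fishel, Yoshinaga}).
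\begin{enumerate}
\item The leading form of its equation is $\prod_{\alpha \in \Phi^+} \alpha^{2k}$.
\item Its cone is free with exponents $(1,kh,\dots,kh)$.
\item It has $(kh+1)^n$ regions, and its complex complement has Euler characteristic $(1-kh)^n$.
\end{enumerate}
These numbers make sense for any real reflection group, and Terao \cite{Terao} proved that the multiarrangement in (1) is always free with exponents $(kh,\dots,kh)$. The arrangement itself has resisted generalization. Translating the mirrors of a noncrystallographic group gives the wrong number of dominant regions \cite{ChenKriloff}, and in type H$_4$ there is no poset with the expected properties of a root poset \cite{CuntzStump}.

\subsection{The Shi hypersurface in type A}
Let $\symm_n$ act on $V = \{x \in \CC^n : x_1 + \cdots + x_n = 0\}$ and put $p_x(t) = (t-x_1)\cdots(t-x_n)$. The braid arrangement is the locus where $0$ is a critical value of $p_x$. Fix a set $\Lambda$ of $k$ nonzero complex numbers. The Shi hypersurface is the locus where some element of $\Lambda$ is a critical value of $p_x$. Its equation
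\begin{equation*}
\prod_{\lambda \in \Lambda} \operatorname{disc}(p_x - \lambda) = 0
\end{equation*}
has leading form $\prod_{i<j}(x_i-x_j)^{2k}$. None of the hyperplanes $x_i = x_j$ is removed. The complement is therefore a {\em branched} cover of its quotient by $\symm_n$, and the branching is what brings in parking functions.

\subsection{Arbitrary type}
For general $W$ we translate the discriminant in $V/W$ along the invariant of highest degree and pull back to $V$. We prove analogs of (1)--(3) for the resulting hypersurface. Our main result is that its complement is aspherical for every real $W$.

The proof of asphericity puts a locally injective metric on a complex made of parking functions. The obstruction to doing so lies at the branch locus. It vanishes because of a Helly property of noncrossing parking functions, which we prove uniformly.

We should be clear about the limits of the analogy. For Weyl groups of rank at least two, our hypersurface is different from $\Shi^k(\Phi)$. Its regions are taken in a real form of $V$ which need not be a linear subspace, and they are indexed by noncrossing objects. We do not construct a root poset, and we make no claim about the Main Conjecture of \cite{Rhoades}.

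\subsection{Related work}
The direction of translation is K. Saito's primitive direction. We rely on Bessis's description of $V/W$ by the Lyashko--Looijenga map \cite{Bessis}. Theorem~\ref{free} is a nonlinear relative of the shift theorem of Abe and Yoshinaga \cite{AbeYoshinaga} for Coxeter multiarrangements.

Our complex is modelled on the classifying space of Brady and Watt \cite{BradyWattKpi} and on the basic construction of Davis \cite{Davis}. In type A, generalizations of the dual braid complex built from shuffle noncrossing partitions are studied by Postel-Vinay \cite{PV1, PV2}. The idea of deriving asphericity from a lattice through Helly or injective geometry is due to Huang and Osajda \cite{HuangOsajda} and to Haettel \cite{Haettel}.

Our own arguments do not use the classification of reflection groups. Some of the results we quote from \cite{Bessis, DJV} were proven using it.

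\subsection{Organization}
{\bf Section 2} collects background. In {\bf Section 3} we define the Shi hypersurface and the parking complex and state our theorems. We prove freeness in {\bf Section 4} and construct the retraction in {\bf Section 5}. {\bf Section 6} proves the Helly property, and {\bf Section 7} uses it to prove asphericity. {\bf Section 8} lists open problems.

\section{Background}

\subsection{Notation}
Let $W$ be an irreducible well-generated complex reflection group acting on $V = \CC^n$. This includes every irreducible real reflection group. Let $\AAA$ be its reflection arrangement. A {\sf flat} is an intersection $X$ of hyperplanes of $\AAA$, and $\AAA^X$ is the arrangement induced on $X$.

Fix basic invariants $f_1,\dots,f_n$ of degrees $d_1 \leq \dots \leq d_n = h$. They identify $V/W$ with $\CC^n$. We write $\bar v$ for the image of $v \in V$, and $e = (0,\dots,0,1) \in V/W$.

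\subsection{Noncrossing parking functions}
Let $c$ be a Coxeter element and let $\ell$ be reflection length. The absolute order interval $NC(W) = [1,c]$ is a lattice, and $\ell(u) = \operatorname{codim} V^u$ for $u \in NC(W)$ \cite{Bessis, BradyWatt}. Write $W_u$ for the pointwise stabilizer of $V^u$.

Call a sequence $(u_1,\dots,u_m)$ in $W$ {\sf reduced} if its product lies in $NC(W)$ and has length $\sum \ell(u_i)$. Subsequences of reduced sequences are reduced.

\begin{defn}[\cite{Rhoades}]
A {\sf $k$-$W$-noncrossing parking function} consists of a reduced factorization $c = w_0 w_1 \cdots w_k$ and a coset $wW_{w_0}$. The group $W$ acts on the set $\Park^{NC}_W(k)$ of these objects by left multiplication of cosets.
\end{defn}

In \cite{Rhoades} the factorization is recorded by the multichain of flats $X_i = V^{w_0 \cdots w_{i-1}}$. For real $W$ we have
\begin{equation}
\label{count}
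|\Park^{NC}_W(k)| = (kh+1)^n.
\end{equation}
This is proven in \cite{Rhoades} for the infinite families and in \cite[Theorem 3.10]{DJV} in general.

\subsection{Free divisors}
Let $Y$ be a hypersurface in affine space with reduced equation $Q$. The module $D(Y)$ consists of the polynomial derivations $\theta$ with $\theta(Q) \in (Q)$. It is reflexive, and $Y$ is {\sf free} if $D(Y)$ is a free module. By Saito's criterion \cite{Saito}, elements of $D(Y)$ form a basis if and only if their coefficient matrix has determinant $Q$ up to a unit. The same holds after localization. If $Y$ is free and $Q$ is homogeneous, the {\sf exponents} of $Y$ are the degrees of the coefficients in a homogeneous basis. The {\sf cone} over $Y$ is defined by $z$ times the homogenization of $Q$ with respect to a new variable $z$.

The module $D(\AAA)$ has a basis $\xi_1,\dots,\xi_n$ of $W$-invariant derivations, where $\xi_j$ has degree $h+1-d_j$ \cite[Section 6.3]{OrlikTerao}. By \cite[Theorem 2.4]{Bessis}, the matrix $(\xi_j(f_i))$ can be written $M_0 + f_n M_1$, where $M_0$ and $M_1$ are matrices over $\CC[f_1,\dots,f_{n-1}]$ and $M_1$ is invertible over this ring. We absorb $M_1$ into the basis. The matrix $U = (\xi_j(f_i))$ then satisfies
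\begin{equation}
\label{translate}
U(\bar v - \lambda e) = U(\bar v) - \lambda I \qquad (\lambda \in \CC).
\end{equation}
Its determinant $\Delta$ is a reduced equation for the discriminant $\AAA/W$.

\subsection{The spectrum}
Let $\Spec(v) = \Spec(\bar v) \in \Sym^n(\CC)$ be the multiset of eigenvalues of $U(\bar v)$. By (\ref{translate}), it records where the line $\lambda \mapsto \bar v - \lambda e$ meets the discriminant. We have $\Spec(tv) = t^h \Spec(v)$.

Consider the pairs $(\bar v,\lambda)$ such that $\lambda$ has larger imaginary part than every point of $\Spec(\bar v)$. They form a contractible set, so we may fix a continuous lift of $\bar v - \lambda e$ to $V$ on this set. A loop $\gamma$ in $\CC \setminus \Spec(\bar v)$ based high in the upper half plane then has a monodromy $\rho_{\bar v}(\gamma) \in W$. For fixed $\gamma$ this is locally constant in $\bar v$. The monodromy of a large circle is a Coxeter element, and we take it to be $c$. (Reversing orientation conventions inverts all group elements and reverses all products, which does not affect what follows.)

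A {\sf lasso} follows a path, its {\sf tail}, toward a point, circles the point once, and returns along the tail. A {\sf distinguished system} for a finite set $\{z_1,\dots,z_r\} \subset \CC$ is a list of simple lassos $\gamma_i$ around $z_i$, disjoint except at the base point, whose product is homotopic to the large circle.

\begin{theorem}[{Bessis \cite[Section 5, Theorem 7.20, Proposition 8.5]{Bessis}}]
\label{bessis}
\hfill
\begin{enumerate}
\item The map $\Spec: V/W \to \Sym^n(\CC)$ is proper with finite fibers.
\item The multiplicity of $0$ in $\Spec(v)$ is the codimension of the smallest flat containing $v$.
\item Let $Z \in \Sym^n(\CC)$ consist of points $z_1,\dots,z_r$ with multiplicities $m_i \geq 0$, and fix a distinguished system for these points. Then $\bar v \mapsto (\rho_{\bar v}(\gamma_1),\dots,\rho_{\bar v}(\gamma_r))$ is a bijection from the fiber of $\Spec$ over $Z$ to the set of factorizations $c = u_1 \cdots u_r$ with $\ell(u_i) = m_i$.
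\end{enumerate}
\end{theorem}

Bessis states (3) for centered configurations and a particular distinguished system. The form above follows by translation and Hurwitz moves. We call $u_i$ the {\sf label} of $z_i$.

\subsection{Injective metric spaces}
A metric space is {\sf injective} if any family of closed balls $B(x^i,r_i)$ with $d(x^i,x^j) \leq r_i + r_j$ for all $i,j$ has a common point. Injective spaces are geodesic and contractible, and their closed balls are injective. The fixed set of a finite group of isometries of an injective space is injective \cite[Proposition 1.2]{Lang}.

\begin{theorem}[{Miesch \cite[Theorem 1.2]{Miesch}}]
\label{miesch}
A complete, locally compact, simply connected, locally injective length space of locally finite combinatorial dimension is injective.
\end{theorem}

Combinatorial dimension is the supremum of the dimensions of the injective hulls of finite subsets. An injective space contains these hulls. The last hypothesis is therefore automatic for a locally injective space of finite topological dimension.

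\section{Definitions and Main Theorems}

\subsection{The Shi hypersurface}
Fix a set $\Lambda$ of $k \geq 1$ nonzero complex numbers. For $\lambda \in \CC$ let
\begin{equation*}
\delta_\lambda := \Delta(f_1,\dots,f_{n-1},f_n - \lambda) = \det(U - \lambda I) \in \CC[V].
\end{equation*}

\begin{defn}
The {\sf Shi hypersurface} $\Shi_W(\Lambda) \subset V$ is the zero set of $\prod_{\lambda \in \Lambda}\delta_\lambda$. Equivalently, it is the set of $v$ such that $\Spec(v)$ meets $\Lambda$.
\end{defn}

The leading form of this equation is $\Delta^k$. For real $W$ this is a multiple of $\prod_{\alpha \in \Phi^+}\alpha^{2k}$. The hypersurface is $W$-stable. If $\Lambda$ is the set of $k^{th}$ roots of unity, it is also stable under the scalar action of $\ZZ_{kh}$.

\begin{example}
Let $W$ have type A$_1$. Then $\delta_\lambda = x^2 - \lambda$. For $\Lambda = \{(j-\frac12)^2 : 1 \leq j \leq k\}$ we get a translate of the extended Shi arrangement.

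Let $W$ have type I$_2(m)$. We may take $f_1 = xy$, $f_2 = x^m + y^m$, and $\Delta = f_2^2 - 4f_1^m$, so that
\begin{equation*}
\delta_1 = x^{2m} + y^{2m} + 1 - 2x^my^m - 2x^m - 2y^m.
\end{equation*}
For $m = 3$ this is the nine-cusped sextic dual to the Fermat cubic. It takes the place of the six lines of the Shi arrangement of type A$_2$.
\end{example}

\begin{theorem}
\label{free}
Let $X$ be a flat of dimension $d \geq 1$ and let $\BBB \subseteq \AAA^X$ be any subarrangement. The cone over $(\Shi_W(\Lambda) \cap X) \cup \BBB$ is free if and only if $\BBB$ is free. If $\BBB$ has exponents $(b_1,\dots,b_d)$, this cone has exponents $(1,kh+b_1,\dots,kh+b_d)$.
\end{theorem}

With $X = V$ and $\BBB = \emptyset$ we get the Shi exponents $(1,kh,\dots,kh)$. With $\BBB = \AAA$ we get the numbers which, for Weyl groups, are the exponents of the extended Catalan arrangement.

\subsection{The parking complex}
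Let $K_k$ be the set of tuples $x = (x^1,\dots,x^k)$ of functions $x^j: (0,1) \to NC(W)$ such that
\begin{itemize}
\item only finitely many values, called the {\sf labels} of $x$, differ from $1$, and
\item the labels form a reduced sequence when read first by $j$ and then from left to right.
\end{itemize}
Fixing the list of labels of each $x^j$ gives an open cell, which is a product of simplices. The cells are attached by two rules. Adjacent labels multiply when their positions collide, and a label is deleted when its position reaches $0$ or $1$. Thus $y$ converges to $x$ if and only if, for every $j$ and every closed interval in $(0,1)$ whose endpoints carry no label of $x^j$, the ordered products of $y^j$ and $x^j$ over this interval eventually agree.

Let $w_j(x)$ be the product of the labels of $x^j$, and define $w_0(x)$ by $c = w_0(x)w_1(x) \cdots w_k(x)$.

\begin{defn}
The {\sf $k$-$W$-parking complex} is $P_W(k) := (W \times K_k)/\sim$, where $(w,x) \sim (w',x')$ if $x = x'$ and $wW_{w_0(x)} = w'W_{w_0(x)}$.
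\end{defn}

This is a finite $n$-dimensional cell complex with an action of $W$. A point $[w,x]$ determines the parking function with factors $w_j(x)$ and coset $wW_{w_0(x)}$. The fibers of the resulting surjection $P_W(k) \to \Park^{NC}_W(k)$ are the {\sf blocks} of $P_W(k)$.

To speak of regions we need a real form of $V$. Let $V_+ := \{v \in V : \Spec(v) \subset [0,\infty)\}$. In type A$_1$ this is the real line.

\begin{theorem}
\label{retract}
\hfill
\begin{enumerate}
\item Suppose $\Lambda \subset \RR_{>0}$. The components of $V_+ \setminus \Shi_W(\Lambda)$ are contractible, and they form a $W$-set isomorphic to $\Park^{NC}_W(k)$.
\item For any $\Lambda$, the complement $V \setminus \Shi_W(\Lambda)$ deformation retracts $W$-equivariantly onto a copy of $P_W(k)$.
\item If $W$ is real, this complement has Euler characteristic $(1-kh)^n$.
\end{enumerate}
\end{theorem}

\subsection{Asphericity and the Helly property}
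The following is our main result.

\begin{theorem}
\label{aspherical}
Let $W$ be real. For every flat $X$, and in particular for $X = V$, the space $X \setminus \Shi_W(\Lambda)$ is a $K(\pi,1)$. Its fundamental group acts freely, properly, and cocompactly by isometries on an injective metric space.
\end{theorem}

Call $wW_u$ a {\sf noncrossing coset} if $u \in NC(W)$. Such a coset determines $u$, so noncrossing cosets are the same as elements of $\Park^{NC}_W(1)$.

\begin{theorem}
\label{helly}
Let $W$ be real. Any family of pairwise intersecting noncrossing cosets has a common element.
\end{theorem}

\begin{example}
Theorem~\ref{helly} fails for arbitrary parabolic cosets. In $\symm_4$, the three cosets
\begin{equation*}
\langle (1,2),(3,4) \rangle, \qquad \langle (1,4),(2,3) \rangle, \qquad (1,2)(3,4)\langle (1,3),(2,4) \rangle
\end{equation*}
meet pairwise but have no common element. The third comes from the crossing partition $\{1,3/2,4\}$.
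\end{example}

\section{Freeness}

We lift $U$ to an operator on vector fields on $V$ by setting
\begin{equation*}
\UU\theta := \sum_{j=1}^n \theta(f_j)\,\xi_j.
\end{equation*}
This operator is $\CC[V]$-linear, raises degree by $h$, and takes values in $D(\AAA)$. We have $(\UU\theta)(f_i) = \sum_j U_{ij}\theta(f_j)$, so the Jacobian matrix of the $f_i$ conjugates $\UU$ to $U$. In particular $\det(\UU - \lambda) = \delta_\lambda$.

\begin{lemma}
\label{tangent}
For any $\theta$ and $\lambda$, the polynomial $((\UU - \lambda)\theta)(\delta_\lambda)$ is divisible by $\delta_\lambda$.
\end{lemma}

\begin{proof}
By the chain rule and (\ref{translate}), its value at $v$ is
\begin{equation*}
\sum_{i,j} \theta(f_j)(v)\, U_{ij}(\bar v - \lambda e)\,\frac{\partial \Delta}{\partial f_i}(\bar v - \lambda e) = \sum_j \theta(f_j)(v)\,(\xi_j\Delta)(\bar v - \lambda e).
\end{equation*}
Each $\xi_j\Delta$ is divisible by $\Delta$ in $\CC[V]^W$, because $\xi_j$ is invariant and lies in $D(\AAA)$.
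\end{proof}

The proof also works when $\lambda$ is an indeterminate killed by $\theta$.

Let $X$ be a flat of dimension $d$. At a point of $X$ all of the $\xi_j$ are tangent to $X$. So $\UU$ restricts to an operator $\UU_X$ on vector fields on $X$, with values in $D(\AAA^X)$, and it induces zero on $V/X$. Therefore
\begin{equation*}
\delta_\lambda|_X = (-\lambda)^{n-d}\det(\UU_X - \lambda).
\end{equation*}

\begin{lemma}
\label{squarefree}
The product $\prod_{\lambda \in \Lambda}\delta_\lambda|_X$ is squarefree and does not vanish identically on any hyperplane of $\AAA^X$.
\end{lemma}

\begin{proof}
For $v \in X$, remove $n-d$ zeros from $\Spec(v)$. This defines a map $X \to \Sym^d(\CC)$ with finite fibers. The multisets having at least two entries in $\Lambda \cup \{0\}$ form a set of dimension at most $d-2$.

Let $v$ be a general point of a component of $\{\delta_\lambda|_X = 0\}$, where $\lambda \in \Lambda$. The component has dimension $d-1$, so $\lambda$ is a simple eigenvalue at $v$ and no other element of $\Lambda$ is an eigenvalue. The multiplicity of $0$ is exactly $n-d$, so $v$ lies on no hyperplane of $\AAA^X$ by Theorem~\ref{bessis}(2). Finally, $\delta_\lambda(tv) = \prod_{u \in \Spec(v)}(t^hu - \lambda)$ has a simple zero at $t=1$. Hence the component occurs with multiplicity one.
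\end{proof}

\begin{proof}[Proof of Theorem~\ref{free}]
Let $Q$ be the defining polynomial of $\BBB$, and put
\begin{equation*}
g := \prod_{\lambda \in \Lambda}(\UU_X - \lambda z^h).
\end{equation*}
This operator is homogeneous of degree $kh$. By Theorem~\ref{bessis}(2) we have $\det \UU_X \neq 0$, so $z$ does not divide $\det g$. By Lemma~\ref{squarefree}, the cone $Y$ in the theorem has reduced equation $zQ\det g$. The module $D(Y)$ is the direct sum of the multiples of the Euler field and
\begin{equation*}
D_0 := \{\theta \in D(Y) : \theta(z) = 0\}.
\end{equation*}

Let $M = \CC[z] \otimes D(\BBB)$. We claim that $D_0 = gM$. The operator $g$ preserves $M$, since $\UU_X$ takes values in $D(\AAA^X) \subseteq D(\BBB)$. The factors of $g$ commute, so each element of $gM$ lies in the image of $\UU_X - \lambda z^h$ for every $\lambda \in \Lambda$. Lemma~\ref{tangent} now gives $gM \subseteq D_0$.

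Localize at a prime of height one. Both modules become free. By Saito's criterion, a basis of $M$ has determinant $Q$ and a basis of $D_0$ has determinant $Q \det g$, up to units. So $gM$ and $D_0$ agree at every such prime. Both are reflexive, which proves the claim.

Thus $D_0$ is isomorphic to $M$ with degrees raised by $kh$, and the theorem follows.
\end{proof}

\section{The parking complex}

\subsection{Moving the spectrum}
For $\Omega \subseteq \CC$, let $V(\Omega) := \{v \in V : \Spec(v) \subset \Omega\}$. We will deform $V(\Omega)$ by deforming $\Omega$.

\begin{lemma}
\label{light}
Let $p: A \to B$ be a proper map with finite fibers between locally compact metric spaces, and let $\gamma: [0,1] \to B$ be a path.
\begin{enumerate}
\item Any lift of $\gamma$ over $[0,1)$ extends to $[0,1]$.
\item Suppose $\gamma$ has exactly one lift starting at $a$. If paths $\gamma_i$ converge uniformly to $\gamma$, then any lifts of the $\gamma_i$ whose starting points converge to $a$ converge uniformly to this lift.
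\end{enumerate}
\end{lemma}

\begin{proof}
A Hausdorff limit of compact connected sets is connected, and a connected subset of a fiber is a point. So within a compact subset of $A$, connected sets whose images have small diameter themselves have small diameter. This proves (1). It also shows that the lifts in (2) are equicontinuous. By the Arzel\`a--Ascoli theorem, every subsequence has a convergent subsequence, and its limit is a lift of $\gamma$ starting at $a$.
\end{proof}

\begin{lemma}
\label{push}
Suppose $0 \in \Omega$. Let $\phi_s: \Omega \to \Omega$, for $0 \leq s \leq 1$, be a homotopy from the identity which fixes $0$ and is injective for each $s<1$. There is a $W$-equivariant homotopy $F_s: V(\Omega) \to V(\Omega)$ from the identity such that $\Spec(F_s(v)) = \phi_s(\Spec(v))$. It fixes every $v$ whose spectrum does not move.
\end{lemma}

\begin{proof}
The map $\Spec: V/W \to \Sym^n(\CC)$ is a covering over the set of multisets with given multiplicities. Indeed, one distinguished system serves for all nearby multisets in this set. By Theorem~\ref{bessis}(3), the labels then split the preimage into open and closed pieces, each of which maps bijectively and properly.

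By Theorem~\ref{bessis}(2), stabilizers are locally constant on the subset of $V$ where the multiplicity of $0$ is given. So $V \to V/W$ restricts to a covering on this subset.

Along the path $\phi_s(\Spec(v))$, the multiplicities and the multiplicity of $0$ are constant for $s<1$. The path therefore has a unique lift starting at $v$ over $[0,1)$. By Lemma~\ref{light}, this lift extends to $[0,1]$ and depends continuously on $v$. The remaining assertions follow from uniqueness.
\end{proof}

Suppose that a distinguished system for $\Spec(\bar v) \cup \{0\}$ begins with a lasso $\gamma_0$ around $0$, with label $w_0$. Continue the tail of $\gamma_0$ all the way to $0$, and lift the path $\bar v - \lambda e$ along it to $V$. The lift ends at a point $\sigma(\bar v)$ over $\bar v$.

\begin{lemma}
\label{stabilizer}
The stabilizer of $\sigma(\bar v)$ is $W_{w_0}$.
\end{lemma}

\begin{proof}
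The circle of $\gamma_0$ lifts to a short path from a point near $\sigma(\bar v)$ to its image under $w_0$. Shrinking the circle shows that $\sigma(\bar v) \in V^{w_0}$. By Theorem~\ref{bessis}, the smallest flat containing $\sigma(\bar v)$ has codimension $\ell(w_0)$, so it equals $V^{w_0}$. The stabilizer of a point is the pointwise stabilizer of the smallest flat containing it.
\end{proof}

\subsection{Proof of Theorem~\ref{retract}}
(1) The set $\Omega = [0,\infty) \setminus \Lambda$ is a union of $k+1$ intervals. Contract each of them linearly to one of its points, using $0$ for the first. By Lemma~\ref{push}, the space $V(\Omega) = V_+ \setminus \Shi_W(\Lambda)$ deformation retracts equivariantly onto the finite set of vectors whose spectrum is supported on these $k+1$ points. By Theorem~\ref{bessis}(3) and Lemma~\ref{stabilizer}, this set has one orbit $W/W_{w_0}$ for each reduced factorization $c = w_0 \cdots w_k$.

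(2) Let $\Gamma \subset \CC \setminus \Lambda$ be a rose made of $k$ piecewise smooth simple closed curves, its {\sf petals}. We require that the petals meet only at $0$, have disjoint interiors, and each enclose one point of $\Lambda$. The space $\CC \setminus \Lambda$ is obtained from $\Gamma$ by attaching $k+1$ cylinders $S^1 \times [0,\infty)$ along their boundary circles. Multiply the second coordinate of each cylinder by $1-s$ and apply Lemma~\ref{push}. This retracts $V \setminus \Shi_W(\Lambda) = V(\CC \setminus \Lambda)$ onto the compact set $V(\Gamma)$.

Cut the unbounded component of $\CC \setminus \Gamma$ along an arc from $0$ which eventually runs straight down. What remains is simply connected and contains the base point. Its boundary runs along the cut to $0$, once around each petal, and back along the cut. Number the petals and parametrize each by $[0,1]$ according to this walk, taken in the direction of the large circle.

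For any finite subset of $\Gamma$ containing $0$, draw tails in the cut region to $0$ and then to the other points in the order of the walk. This gives a distinguished system. By Theorem~\ref{bessis}(3), recording the labels on the petals is a bijection $V(\Gamma)/W \to K_k$. If $\bar v$ corresponds to $x$, the label of $0$ is $w_0(x)$.

Consider an arc of a petal whose endpoints avoid the spectrum. The product of the labels on this arc is the monodromy of one loop around the arc, so it is locally constant. Our bijection is therefore continuous. By compactness it is a homeomorphism.

The tail leading to $0$ is the same for all $\bar v \in V(\Gamma)/W$, and it avoids $\Gamma$ until its endpoint. By Lemma~\ref{light}, the section $\sigma: K_k \to V(\Gamma)$ is continuous. By Lemma~\ref{stabilizer}, the map $(w,x) \mapsto w\sigma(x)$ induces a continuous equivariant bijection $P_W(k) \to V(\Gamma)$. This too is a homeomorphism by compactness.

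(3) Let $\zeta$ and $\mu = \zeta^{-1}$ be the zeta and M\"obius functions of $NC(W)$. The function
\begin{equation*}
N(m) := \sum_{u \in NC(W)} [W:W_u]\, \zeta^m(u,c)
\end{equation*}
is a polynomial in $m \in \ZZ$. For $m \geq 1$ it counts $\Park^{NC}_W(m)$, so $N(m) = (mh+1)^n$ by (\ref{count}).

By Hall's theorem, counting the reduced factorizations of $u$ into $r$ nontrivial factors with sign $(-1)^r$ gives $\mu(1,u)$. The cells in a block with factors $(w_0,\dots,w_k)$ therefore contribute $\prod_{j \geq 1}\mu(1,w_j)$ to the Euler characteristic. We have $[1,w_j] \cong [w_0 \cdots w_{j-1},\, w_0 \cdots w_j]$, so the sum over all blocks is $N(-k) = (1-kh)^n$. \qed

\section{The Helly property}

For the rest of the paper $W$ is real. In this section we regard $V$ as a Euclidean space, and we choose the positive roots $\Phi^+$ so that $c$ is a bipartite Coxeter element.

For $u \in NC(W)$, the reflections in $W_u$ are the reflections below $u$. An intersection of parabolic subgroups is generated by reflections, so
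\begin{equation}
\label{meet}
W_u \cap W_v = W_{u \wedge v}.
\end{equation}
Moreover, $u$ is a Coxeter element of $W_u$, and $[1,u]$ is the noncrossing partition lattice of $W_u$. Let $\Phi^+_u$ be the set of positive roots of $W_u$, and let $\cone(u)$ be the convex cone they span.

\begin{theorem}[{Brady and Watt \cite[Section 7]{BradyWatt}}]
\label{fan}
There is a simplicial fan, whose rays are spanned by the positive roots, such that $\cone(u)$ is a union of cones of this fan for every $u \in NC(W)$.
\end{theorem}

It follows that $\cone(u) \cap \cone(v)$ is a union of cones spanned by subsets of $\Phi^+_u \cap \Phi^+_v$. Hence
\begin{equation}
\label{cones}
\cone(u) \cap \cone(v) = \cone(u \wedge v).
\end{equation}
The corresponding statement for the linear spans of these cones is false.

\begin{lemma}
\label{orbits}
If $\omega \in V$ is dominant and $u,v \in NC(W)$, then $W_u\omega \cap W_v\omega = W_{u \wedge v}\,\omega$.
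\end{lemma}

\begin{proof}
The left side contains $\omega$ and is stable under $W_{u \wedge v}$. Each $W_{u \wedge v}$-orbit in it contains a vector $\omega'$ which is dominant for $\Phi^+_{u \wedge v}$. It suffices to show that $\omega' = \omega$.

Let $\beta = \omega - \omega'$. Since $\omega$ is dominant for $\Phi^+_u$ and $\omega' \in W_u\omega$, we have $\beta \in \cone(u)$. Likewise $\beta \in \cone(v)$, so $\beta \in \cone(u \wedge v)$ by (\ref{cones}). Therefore $\langle \beta,\omega\rangle$ and $\langle \beta,\omega'\rangle$ are both nonnegative. Their sum is $|\omega|^2 - |\omega'|^2 = 0$, so both vanish. Their difference is $|\beta|^2$, so $\beta = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{helly}]
We use induction on the rank. The statement passes to direct products, so it is available for reducible groups of smaller rank.

We may assume that some member of the family is a proper subset of $W$. It lies in a coset $wW_a$, where $a$ is a coatom of $NC(W)$, and this coset meets every member of the family. After left translation we may assume $w = 1$.

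The noncrossing line $V^a$ is $W$-conjugate to the line through a fundamental weight $\omega$, and that line is also noncrossing. By \cite[Lemma 5.3]{ARR}, two $W$-conjugate noncrossing lines are conjugate under a power of $c$. Conjugation by $c$ permutes the noncrossing cosets. We may therefore assume that $W_a$ is the stabilizer of $\omega$.

Let $C$ and $C'$ be members of the family, and write $C = yW_u$ and $C' = yW_v$ with $y \in C \cap C'$. Since $C$ meets the stabilizer of $\omega$, we have $y^{-1}\omega \in W_u\omega$. In the same way $y^{-1}\omega \in W_v\omega$. By Lemma~\ref{orbits}, there is $p \in W_{u \wedge v}$ with $y^{-1}\omega = p\omega$. Then $yp \in C \cap C' \cap W_a$.

Thus the sets $C \cap W_a$ meet pairwise. By (\ref{meet}) they are noncrossing cosets in $W_a$, so they have a common element by induction.
\end{proof}

\section{Asphericity}

Write $u \perp v$ if $(u,v)$ is a reduced sequence. This relation is not symmetric. It is equivalent both to $v \leq u^{-1}c$ and to $u \leq cv^{-1}$. It is therefore preserved by decreasing either argument, and by taking joins in either argument.

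If $u \perp v$, then $uv = u \vee v$. Indeed, $uv$ lies above $u$ and $v$, while $V^{u \vee v} \subseteq V^u \cap V^v \subseteq V^{uv}$. It follows by induction that $(u_1,\dots,u_m)$ is reduced if and only if $u_a \perp u_b$ for all $a<b$. In that case its product is its join.

\subsection{A local model}
Cutting every petal of a rose leaves a star. We first put a metric on the analog of $P_W(k)$ for a star with $m$ infinite legs.

A point $x$ of the space $Y_m$ consists of the following data.
\begin{itemize}
\item Weakly decreasing, left continuous step functions $x_1,\dots,x_m: (0,\infty) \to NC(W)$, eventually equal to $1$, with $x_a(s) \perp x_b(t)$ for all $a<b$ and all $s,t$.
\item Cosets $\hat x(s) = wW_{x_0(s)}$ for $s>0$, where $x_0(s) := c\,(x_1(s) \cdots x_m(s))^{-1}$ and $w$ does not depend on $s$.
\end{itemize}
Think of $x_a(s)$ as the product of the labels on leg $a$ at distance at least $s$ from the center. The cosets $\hat x(s)$ increase with $s$. The {\sf spectrum} of $x$ is the multiset of $n$ points on the star which has a point of multiplicity $j$ wherever $\ell(x_a)$ drops by $j$, and has its remaining points at the center.

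We say that $y$ converges to $x$ if, for each $s$ at which no $x_a$ jumps, we eventually have $y_a(s) = x_a(s)$ for all $a$ and $\hat y(s) = \hat x(s)$. The points whose spectrum lies in a given compact part of the star form a compact set, since they form a finite union of closed cells.

For $r \geq 0$, write $x \sim_r y$ if the following hold for all $s,t>0$.
\begin{enumerate}
\item[(i)] For all $a$, we have $x_a(s+r) \leq y_a(s)$ and $y_a(s+r) \leq x_a(s)$.
\item[(ii)] If $s+t>r$ and $a<b$, then $x_a(s) \perp y_b(t)$ and $y_a(t) \perp x_b(s)$.
\item[(iii)] If $s+t>r$, then $\hat x(s) \cap \hat y(t) \neq \emptyset$.
\end{enumerate}
These conditions hold for large $r$ and persist as $r$ grows. By left continuity there is a least $r$ for which they hold. Call it $d(x,y)$.

\begin{lemma}
\label{metric}
The function $d$ is a metric which induces the topology of $Y_m$. For fixed $x$ and all $y$ sufficiently near $x$, the distance $d(x,y)$ is the largest distance from a point of the spectrum of $y$ to the nearby point of the spectrum of $x$.
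\end{lemma}

\begin{proof}
Clearly $d$ is symmetric, and $x \sim_0 y$ if and only if $x = y$. Suppose $x \sim_r y \sim_{r'} z$. We check that $x \sim_{r+r'} z$. Condition (i) is immediate. If $s+t>r+r'$, then $s>r$ or $t>r'$, and by symmetry we may assume $s>r$. Then $x_a(s) \leq y_a(s-r)$ for all $a$, so $x_0(s) \geq y_0(s-r)$. The cosets $\hat x(s)$ and $\hat y(s-r)$ meet, so $\hat x(s) \supseteq \hat y(s-r)$. Since $(s-r)+t>r'$, conditions (ii) and (iii) for $x,z$ follow from those for $y,z$.

By (i) and (iii), convergence with respect to $d$ implies convergence in the sense above. Conversely, let $y$ be near $x$. Then $y$ arises by splitting each jump of $x$ into nearby jumps and creating some jumps near the center. For some small $\epsilon$ we have $x_a(0+) = y_a(\epsilon)$ and $\hat x(0+) = \hat y(\epsilon)$. So $x_a(s) \leq y_a(\epsilon)$ and $\hat x(s) \supseteq \hat y(0+)$ for every $s$, and (ii) and (iii) hold for all $s,t$. Condition (i) holds exactly when each jump of $y$ is within $r$ of the point it came from. This proves the formula for $d(x,y)$, and shows that the two topologies agree.
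\end{proof}

\begin{proposition}
\label{injective}
The metric space $Y_m$ is injective.
\end{proposition}

\begin{proof}
Closed balls are compact, so it is enough to treat finite families. Suppose $x^i \sim_{r_i+r_j} x^j$ for all $i,j$. Define
\begin{equation*}
z_a(s) := \bigvee_i x^i_a(s+r_i), \qquad \hat z(s) := \bigcap_i \hat x^i(s+r_i).
\end{equation*}

We first check that $z \in Y_m$. For $a<b$, condition (ii) gives $x^i_a(s+r_i) \perp x^j_b(t+r_j)$ for all $i,j$. Taking joins gives $z_a(s) \perp z_b(t)$. The product of a reduced sequence is its join, and $u \mapsto cu^{-1}$ is an anti-automorphism of $NC(W)$, so
\begin{equation*}
z_0(s) = \bigwedge_i x^i_0(s+r_i).
\end{equation*}
The cosets $\hat x^i(s+r_i)$ meet pairwise by (iii). By Theorem~\ref{helly} and (\ref{meet}), their intersection $\hat z(s)$ is a coset of $W_{z_0(s)}$. These cosets increase with $s$, so they have a common representative. Thus $z \in Y_m$.

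Now fix $j$. We show that $z \sim_{r_j} x^j$. For (i), we have $x^j_a(s+r_j) \leq z_a(s)$ by definition, and
\begin{equation*}
z_a(s+r_j) = \bigvee_i x^i_a(s+r_i+r_j) \leq x^j_a(s).
\end{equation*}
Suppose $s+t>r_j$, so that $(s+r_i)+t>r_i+r_j$ for every $i$. Condition (ii) for $z,x^j$ follows from condition (ii) for the pairs $x^i,x^j$ by taking joins. The coset $\hat x^j(t)$ meets every $\hat x^i(s+r_i)$, so a second application of Theorem~\ref{helly} shows that it meets $\hat z(s)$. This is (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{aspherical}}
Identify $P = P_W(k)$ with $V(\Gamma)$, and give each petal of $\Gamma$ length one. Define the distance between two multisets in $\Sym^n(\Gamma)$ to be the minimum, over all matchings, of the largest distance between matched points. Define the length of a path in $P$ to be the length of its image under $\Spec$. This notion of length is $W$-invariant. We claim that it defines a length metric on $P$ which is locally isometric to $Y_{2k}$.

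Given a point of $P$, choose on each petal a position $p_j \in (0,1)$ which carries no label. On the open set of $[w,x] \in P$ with no labels at these positions, let
\begin{align*}
x_{2j-1}(s) &:= \text{the ordered product of the labels of $x^j$ on $[s,p_j)$,} \\
x_{2j}(s) &:= \text{the ordered product of the labels of $x^j$ on $(p_j,1-s]$,}
\end{align*}
and let $\hat x(s) := wW_{x_0(s)}$. Chains below $u \in NC(W)$ correspond to reduced factorizations of $u$, through either prefixes or suffixes, and reducedness can be tested on pairs. So these formulas give a homeomorphism onto the open subset of $Y_{2k}$ where the spectrum on legs $2j-1$ and $2j$ lies at distance less than $p_j$ and $1-p_j$, respectively.

In such a chart, the length of a path $\gamma$ agrees with its $d$-length. Indeed, by Lemma~\ref{metric} each time $t$ has a neighborhood on which $d(\gamma(t),\gamma(t'))$ is the distance between the two spectra. By compactness, any partition of the time interval has a refinement in which every step is of this form for one of its two endpoints. The two lengths are therefore suprema of the same sums. Since $Y_{2k}$ is geodesic, the claim follows.

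By Proposition~\ref{injective}, the finite connected complex $P$ is a locally injective length space. By Theorem~\ref{miesch}, its universal cover $\widetilde P$ is injective, and hence contractible. Together with Theorem~\ref{retract}(2), this proves the theorem for $X = V$.

For a general flat $X$, let $G$ be its pointwise stabilizer. The equivariant retraction of Theorem~\ref{retract}(2) restricts to a deformation retraction of the connected space $X \setminus \Shi_W(\Lambda)$ onto the fixed set $P^G$. Lift the action of $G$ to $\widetilde P$ so that it fixes a point over $0 \in V$. Then $\widetilde P^G$ is a union of components of the preimage of $P^G$, so it covers $P^G$. As the fixed set of a finite group of isometries, $\widetilde P^G$ is injective. It is thus a contractible universal cover of the compact space $P^G$, and the deck group acts on it by isometries. \qed

\section{Open problems}

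Theorems~\ref{free} and \ref{retract}(1),(2) hold for all well-generated groups. The proof of Theorem~\ref{helly} uses positive roots and dominant weights, which have no complex counterparts.

\begin{problem}
For which well-generated complex reflection groups is $V \setminus \Shi_W(\Lambda)$ a $K(\pi,1)$?
\end{problem}

A Weyl group now has two free deformations of the multiarrangement $\prod \alpha^{2k}$ with the same exponents. The regions of one are nonnesting objects, and the regions of the other are noncrossing objects.

\begin{problem}
For $W$ crystallographic, can $\Shi^k(\Phi)$ be joined to $\Shi_W(\Lambda)$ by a family of reduced hypersurfaces whose cones are free?
\end{problem}

The Betti numbers of the complement of $\Shi^k(\Phi)$ are the coefficients of $(1+kht)^n$. For the Shi hypersurface we have computed only their alternating sum.

\begin{problem}
Determine the cohomology of $P_W(k)$ as a graded $W$-module.
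\end{problem}

\end{document}
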